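\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{The asymptotic weak spatial mixing threshold\\ for colorings of triangle-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the influence of a distant boundary condition on a uniformly random proper $q$-coloring of a graph of maximum degree $\Delta$. This influence is conjectured to decay exponentially whenever $q\geqslant\Delta+1$. We prove exponential decay on every triangle-free graph for $q\geqslant\Delta+C\sqrt\Delta\log\Delta$, where $C$ is an absolute constant. This determines the threshold for triangle-free graphs up to a factor $1+o(1)$; the previous bound was about $1.763\Delta$. On arbitrary graphs we obtain the same conclusion for $q\geqslant(1+1/e)\Delta+C\sqrt\Delta\log\Delta$. In both cases every Gibbs measure is invariant under permutations of the colors. The proof represents two color classes exactly as a hard-core model on a random hypergraph, and shows that a convex potential decreases along the tree recursion of that model.
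\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the decay of correlations for proper colorings of graphs with cycles. We fix the colors far from a vertex, in the worst possible way, and ask whether the color of that vertex is still nearly uniform. Our main result shows that on triangle-free graphs this happens with asymptotically as few colors as on trees.

Let $G=(V,E)$ be a finite graph of maximum degree at most $\Delta$, where $\Delta\geqslant2$. We write $u\sim v$ for adjacent vertices, $N(v)$ for the set of neighbors of $v$, and $B_r(v)$ for the ball of radius $r$ around $v$. Let $[q]=\{1,\ldots,q\}$. A boundary condition is a map $\xi:\Lambda\to[q]$ on a set $\Lambda\subseteq V$, and it is admissible if it extends to a proper $q$-coloring of $G$. Vertices outside $\Lambda$ are called free. For admissible $\xi$, let $\mu^\xi$ be the uniform measure on the proper colorings $\sigma$ that extend $\xi$. This is the antiferromagnetic Potts model at zero temperature.

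A family of graphs has \emph{weak spatial mixing} with $q$ colors if there are constants $C,c>0$ such that
\begin{equation}\label{eq:wsm}
\left|\mu^\xi[\sigma_v=i]-\frac1q\right|\leqslant Ce^{-c\,\dist(v,\Lambda)}
\end{equation}
for every graph in the family, every admissible $\xi$, every free vertex $v$ and every color $i$. By symmetry of the colors, this is equivalent to the usual definition, which compares the marginals at $v$ under two boundary conditions.

It is a longstanding conjecture that the graphs of maximum degree $\Delta$ have weak spatial mixing if and only if $q\geqslant\Delta+1$. This is the zero-temperature case of a conjecture on the Potts model recorded by Chen, Liu, Mani and Moitra~\cite[Section~1.2]{CLMM}. The following heuristic explains the threshold. If the neighbors of a vertex receive roughly independent colors, about $qe^{-\Delta/q}$ colors remain available at the vertex. A single color class should then resemble a hard-core model whose fugacity is the reciprocal of this number. The hard-core model forgets its boundary when the fugacity is below roughly $e/\Delta$~\cite{Weitz}, and
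\begin{equation}\label{eq:heuristic}
\frac{e^{\Delta/q}}{q}<\frac e\Delta\quad\Longleftrightarrow\quad q>\Delta.
\end{equation}
The difficulty is that the fugacities are created by the other color classes, which feel the boundary as well. On a tree this feedback is described by a recursion in $q$ variables. On a graph with many short cycles there is no such closed recursion.

On trees the threshold is understood. Jonasson~\cite{Jonasson} proved that the boundary is forgotten on the $\Delta$-regular tree when $q\geqslant\Delta+1$, while frozen colorings exist when $q\leqslant\Delta$~\cite{BW}. Wu, Xu and Yang~\cite{WXY} recently determined the uniqueness threshold on regular trees at every temperature. Strong spatial mixing on trees was proved for $q\geqslant\Delta+3$ in~\cite{CLMM}. For multi-spin systems, results on trees need not transfer to other graphs~\cite{Sly}, and the known bounds for colorings are much weaker there. On general graphs, Dobrushin's criterion gives \eqref{eq:wsm} for $q>2\Delta$~\cite{SalasSokal}. Bencs, Berrekkal and Regts~\cite{BBR} passed this barrier by a small constant factor for the related property of absence of zeros. On triangle-free graphs, Goldberg, Martin and Paterson~\cite{GMP} and Gamarnik, Katz and Misra~\cite{GKM} proved spatial mixing above approximately $1.763\Delta$. To our knowledge this has remained the best constant for weak spatial mixing on that class; see \cite[Table~1]{CLMM}.

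The corresponding sampling problem has advanced further. For large $\Delta$, Glauber dynamics mixes rapidly with $(1+\delta)\Delta$ colors under a constant girth assumption, by work of Jain, Mizgerd and Vigoda~\cite{JMV} and of Chen and Liu~\cite{ChenLiu}. By comparison with hidden hard-core models, Yang~\cite{Yang} proved rapid mixing above $(1+1/e)\Delta$. Shao and Shi~\cite{ShaoShi} reached $1.1555\Delta$ on general graphs and $(1+\delta)\Delta$ on triangle-free graphs. Bounds on the dynamics do not in general control a worst-case boundary when spheres grow exponentially. For example, the Ising model on a tree has bounded relaxation time in part of its nonuniqueness regime~\cite{BKMP}.

\subsection{Main result}

For a set $\Gamma$ of vertices, let $\mu^\xi_\Gamma$ be the law of $\sigma|_\Gamma$ under $\mu^\xi$. For colors $a\neq b$, let $\xi^{ab}$ be obtained from $\xi$ by exchanging $a$ and $b$. Then $\mu^{\xi^{ab}}$ is the image of $\mu^\xi$ under the same exchange.

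\begin{theorem}[Weak spatial mixing]\label{thm:main}
There is an absolute constant $K$ with the following property. Let $G$ have maximum degree at most $\Delta$, let
\begin{equation}\label{eq:eta}
\frac{K\log\Delta}{\sqrt\Delta}\leqslant\eta\leqslant\frac1{10},
\end{equation}
and suppose that one of the following holds:
\begin{enumerate}
\item[(T)] $G$ is triangle-free and $q\geqslant(1+\eta)\Delta$;
\item[(G)] $q\geqslant(1+1/e+\eta)\Delta$.
\end{enumerate}
Then for every admissible $\xi:\Lambda\to[q]$, every free vertex $v$ and every color $i$,
\begin{equation}\label{eq:main}
\left|\mu^\xi[\sigma_v=i]-\frac1q\right|\leqslant2e^{-\eta\,\dist(v,\Lambda)/64}.
\end{equation}
More generally, for every set $\Gamma$ of free vertices and all colors $a\neq b$,
\begin{equation}\label{eq:main-set}
\bigl\|\mu^\xi_\Gamma-\mu^{\xi^{ab}}_\Gamma\bigr\|_{\mathrm{TV}}
\leqslant4\sum_{v\in\Gamma}e^{-\eta\,\dist(v,\Lambda)/64}.
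\end{equation}
\end{theorem}

Let $q_\Delta$ be the least integer such that the triangle-free graphs of maximum degree at most $\Delta$ have weak spatial mixing for every $q\geqslant q_\Delta$.

\begin{corollary}[Asymptotic threshold]\label{cor:threshold}
There is an absolute constant $C$ such that, for every $\Delta\geqslant2$,
\[
\Delta+1\leqslant q_\Delta\leqslant\Delta+C\sqrt\Delta\log\Delta.
\]
The family of all graphs of maximum degree at most $\Delta$ has weak spatial mixing whenever $q\geqslant(1+1/e)\Delta+C\sqrt\Delta\log\Delta$.
\end{corollary}

On infinite graphs, Gibbs measures are understood in the sense of Dobrushin, Lanford and Ruelle. The theorem rules out antiferromagnetic order in all of them, with no assumption on the growth of the graph.

\begin{corollary}[No symmetry breaking]\label{cor:gibbs}
Let $G$ be an infinite graph satisfying the other hypotheses of Theorem~\ref{thm:main}. Every Gibbs measure for proper $q$-colorings of $G$ is invariant under all permutations of the colors.
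\end{corollary}

These results prove the conjecture for triangle-free graphs in its asymptotic form. They do not reach the exact value $\Delta+1$, and in the presence of triangles a constant factor remains. We also do not claim strong spatial mixing, or uniqueness of the Gibbs measure: on a graph with cycles, Corollary~\ref{cor:gibbs} leaves open the coexistence of two color-symmetric measures.

\subsection{Outline of the proof}

Our descent step resembles the argument of Wu, Xu and Yang~\cite{WXY}. They write the tree recursion in logarithmic coordinates, where the contributions of the children add. Jensen's inequality for a convex potential then replaces many different children by one, and a scalar inequality shows that the potential decreases globally. Their potential has the form $\sum_ie^{cy_i}-q$, where $y$ is the centered logarithm of a marginal.

Our messages will not be normalized, and our potential has this form with $c=1$, multiplied by the geometric mean. For $r_1,\ldots,r_k\geqslant0$, set
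\begin{equation}\label{eq:Phi}
\Phi(r_1,\ldots,r_k):=\sum_{i=1}^kr_i-k\Bigl(\prod_{i=1}^kr_i\Bigr)^{1/k}.
\end{equation}
For positive $r$ with geometric mean $g$ and centered logarithm $y$, this equals $g\bigl(\sum_ie^{y_i}-k\bigr)$. We use $\Phi$ twice. With $k=q$, its nonnegativity shows that about $q/e$ colors or more are available at a typical vertex of a triangle-free graph. With $k=2$, it measures the difference between two colors, and each step of the recursion multiplies it by about $\Delta/e$ divided by the number of available colors. The product is $\Delta/q$, in agreement with \eqref{eq:heuristic}. The case $k=2$ is the square-root potential familiar from two-spin systems~\cite{LLY,SSSY}. The estimate on available colors is a form of the local uniformity argument of~\cite{DF,GMP}.

The main task is to find a recursion on $G$ to which this potential applies. Fix two colors $a$ and $b$. In Section~\ref{sec:hidden} we recolor the vertices of these colors with the remaining $q-2$ colors, and record some extra randomness. Conditionally on the resulting data, the two color classes form exactly a hard-core model on a hypergraph. Moreover, the data have the same law under $\xi$ and $\xi^{ab}$. We therefore never need to understand how the boundary affects the other colors, and this removes the feedback described above.

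The idea that a coloring hides a hard-core model comes from~\cite{ShaoShi,Yang}, and working with two colors at a time goes back to Wang, Swendsen and Koteck\'y~\cite{WSK}. The new point is to hide two colors symmetrically. Recoloring adjacent vertices makes their weights interact, and we convert this interaction into a few additional hyperedges by recording the failed trials of a rejection sampler. The hypergraph model satisfies a tree recursion of the type introduced by Weitz~\cite{Weitz} and by Liu and Lu~\cite{LiuLu}.

Section~\ref{sec:descent} proves the descent of the potential. It can fail at vertices with too few available colors or too many hyperedges. Section~\ref{sec:bad} shows that well-separated vertices of this kind are jointly very unlikely. In Section~\ref{sec:uniform} we iterate the descent, deleting a ball around each such vertex when we meet it. Section~\ref{sec:gibbs} proves the corollaries.

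\paragraph{Conventions.}
In Sections~\ref{sec:hidden}--\ref{sec:uniform} we assume the hypotheses of Theorem~\ref{thm:main}, and put
\[
\eps:=\frac2{\eta\Delta}.
\]
By \eqref{eq:eta}, taking $K$ large makes $\Delta$, $\eta\Delta$ and $\eta^2\Delta$ larger than any given absolute constant. We use this without further comment. In particular,
\begin{equation}\label{eq:eps}
\frac1{q-2-\Delta}\leqslant\eps\leqslant\frac\eta{10^4}.
\end{equation}

\section{The two-color model and its tree recursion}\label{sec:hidden}

\subsection{Hiding two colors}

Fix distinct colors $a,b$, and let $\mathcal C=[q]\setminus\{a,b\}$. Fix a total order on the free vertices. Sample $\sigma$ from $\mu^\xi$, and let
\[
U:=\{v\notin\Lambda:\sigma_v\in\{a,b\}\}.
\]
We say that a neighbor $w$ of a free vertex $v$ is \emph{hidden from $v$} if $v,w\in U$ and $w$ is later than $v$. We construct the data in two steps.

\emph{Step 1: recoloring.}
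Put $\tau_v=\sigma_v$ for $v\notin U$, including $v\in\Lambda$. For a free vertex $v$, let
\[
F_v:=\mathcal C\setminus\{\tau_w:w\sim v,\ w\text{ is not hidden from }v\}.
\]
Go through the vertices $v\in U$ in order, and choose $\tau_v$ uniformly from $F_v$. At that time $F_v$ is already determined, and $|F_v|\geqslant q-2-\Delta>0$. The result $\tau$ is a proper coloring that uses only colors of $\mathcal C$ on the free vertices. Define
\[
r_v:=|\mathcal C\setminus\tau(N(v))|,
\qquad
N_c(v):=\{w\sim v:\tau_w=c\}\quad(c\in\mathcal C).
\]
Then $|F_v|\geqslant r_v\geqslant1/\eps$, and $|F_v|=r_v$ when $v\notin U$.

\emph{Step 2: failed trials.}
Given $\sigma$ and $\tau$, independently for each free vertex $v$, draw independent uniform colors from $\mathcal C$ until one lies in $F_v$. Let $\kappa_v$ be the sequence of colors drawn before that, and let $k_v\geqslant0$ be its length. Every entry of $\kappa_v$ belongs to $\tau(N(v))$.

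The data are
\[
\omega:=(\tau_v,\kappa_v)_{v\notin\Lambda}.
\]

From $\omega$ we build a hypergraph $\mathcal H$. Its vertices, called \emph{sites}, are the pairs $(v,i)$ with $v$ free and $i\in\{a,b\}$. We say that $(v,i)$ lies over $v$. The edges form an indexed family, with three types:
\begin{enumerate}
\item[(1)] $\{(v,i),(w,i)\}$ for adjacent free vertices $v,w$ and $i\in\{a,b\}$;
\item[(2)] $\{(v,a),(v,b)\}$ for each free vertex $v$;
\item[(3)] $\{(v,a)\}\cup(N_c(v)\times\{b\})$ and $\{(v,b)\}\cup(N_c(v)\times\{a\})$, for each free vertex $v$ and each color $c$ occurring in $\kappa_v$ such that all vertices of $N_c(v)$ are free and later than $v$.
\end{enumerate}
Two sites of the same edge lie over vertices at distance at most $2$. A site over $v$ belongs to at most
\begin{equation}\label{eq:Dv}
D_v:=\#\{\text{distinct entries of }\kappa_v\}+\#\{w\sim v:\ w\text{ free},\ \tau_v\text{ occurs in }\kappa_w\}
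\end{equation}
edges of type (3). Since $D_v\leqslant2\Delta$, every site belongs to at most $3\Delta+1$ edges.

Give the site $(v,i)$ the fugacity
\[
\lambda_{(v,i)}:=
\begin{cases}
0,&\text{if $\xi_w=i$ for some neighbor $w\in\Lambda$ of $v$},\\
1/r_v,&\text{otherwise}.
\end{cases}
\]
Define $\lambda'$ in the same way with $\xi^{ab}$ in place of $\xi$. The numbers $r_v$ and the hypergraph $\mathcal H$ are the same for both boundary conditions. Thus $\lambda,\lambda'\leqslant\eps$, and $\lambda=\lambda'$ over all vertices at distance at least $2$ from $\Lambda$.

A set $I$ of sites is independent if it contains no edge. The hard-core model with fugacities $\lambda$ is the law on independent sets proportional to $\lambda^I:=\prod_{z\in I}\lambda_z$.

\begin{lemma}[Two-color representation]\label{lem:hidden}
The data $\omega$ have the same law under $\xi$ and under $\xi^{ab}$. Conditionally on $\omega$, the set
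\[
I:=\{(v,\sigma_v):v\in U\}
\]
follows the hard-core model on $\mathcal H$, with fugacities $\lambda$ under $\xi$ and $\lambda'$ under $\xi^{ab}$.
\end{lemma}

\begin{proof}
Exchanging $a$ and $b$ maps $\mu^\xi$ to $\mu^{\xi^{ab}}$, and changes neither $U$ nor the sets $F_v$. This proves the first statement.

Fix a value of $\omega$ with positive probability. Given $\omega$, the set $I$ determines $\sigma$. We first decide which sets $I$ are possible.

Since $\tau$ is proper, $I$ describes a proper coloring extending $\xi$ exactly when it contains no edge of type (1) or (2) and no site of fugacity zero. Properness of $\tau$ also gives $\tau_v\in F_v$, so Step~1 imposes no further condition. Step~2 requires that no entry $c$ of $\kappa_v$ belong to $F_v$. As $N_c(v)$ is nonempty, this fails exactly when $v\in U$ and all of $N_c(v)$ is hidden from $v$. Adjacent vertices of $U$ have opposite colors, so this happens exactly when $I$ contains the corresponding edge of type (3).

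For a possible set $I$, Step~1 produces $\tau$ with probability $\prod_{v\in U}|F_v|^{-1}$. Step~2 then produces $\kappa_v$ with probability $|F_v|(q-2)^{-k_v-1}$. If $Z$ is the number of colorings extending $\xi$, the joint probability of $I$ and $\omega$ is therefore
\[
\frac1Z\prod_{v\in U}\frac1{|F_v|}\prod_{v\notin\Lambda}\frac{|F_v|}{(q-2)^{k_v+1}}
=\frac1Z\Biggl(\prod_{v\notin\Lambda}\frac{r_v}{(q-2)^{k_v+1}}\Biggr)\prod_{v\in U}\frac1{r_v}.
\]
Here the factors $|F_v|$ cancel for $v\in U$, and $|F_v|=r_v$ for $v\notin U$. The expression in parentheses depends only on $\omega$, and the last product is $\lambda^I$. The same computation applies to $\xi^{ab}$.
\end{proof}

\subsection{Minors and the product formula}

A \emph{minor} of a hypergraph is obtained by keeping a subset of the sites and a subfamily of the edges, and replacing each kept edge by a nonempty subset consisting of kept sites. A minor of a minor is a minor. For a minor $H$ of $\mathcal H$, let $\Prob_H$ be the hard-core model on $H$ with fugacities $\lambda$, and put
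\[
x_H(z):=\Prob_H[z\in I].
\]
A prime always denotes the same quantity for $\lambda'$. Since subsets of independent sets are independent,
\begin{equation}\label{eq:x-small}
x_H(z),\ x'_H(z)\leqslant\eps.
\end{equation}

We use two particular minors. For a set $T$ of sites, $H-T$ is obtained by deleting $T$ and all edges meeting $T$. It describes the model conditioned on $I\cap T=\emptyset$. For a site $z$, the minor $H/z$ is obtained by discarding any edges equal to $\{z\}$, and then removing $z$ from the site set and from all other edges. If $x_H(z)>0$, it describes the other sites conditioned on $z\in I$.

\begin{lemma}[Product formula]\label{lem:product}
Let $H$ be a minor of $\mathcal H$, and let $A\subseteq T$ be sets of sites of $H$. List as $f_1,\ldots,f_k$ the sets $h\setminus T$, where $h$ ranges over the edges of $H$ with $\emptyset\neq h\cap T\subseteq A$. Then
\begin{equation}\label{eq:Q}
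\Prob_H[I\cap T=A]=\Prob_H[I\cap T=\emptyset]\;\lambda^A\,Q(A),
\end{equation}
where $Q(A)=0$ if some $f_j$ is empty, and otherwise
\begin{equation}\label{eq:product}
Q(A)=\exp\Bigl(-\sum_{j=1}^ku_j\Bigr),
\qquad
u_j=-\log\Bigl(1-\prod_{z\in f_j}x_{H_{j,z}}(z)\Bigr).
\end{equation}
Each $H_{j,z}$ is a minor of $H$ with no site in $T$, and does not depend on the fugacities.
\end{lemma}

\begin{proof}
For a set $J$ of sites outside $T$, the union $A\cup J$ is independent in $H$ exactly when $J$ is independent in $H-T$ and contains no $f_j$. This gives \eqref{eq:Q} with
\[
Q(A)=\Prob_{H-T}[f_j\not\subseteq I\text{ for all }j],
\]
which vanishes if some $f_j$ is empty.

Otherwise, let $H_j$ be $H-T$ with the edges $f_1,\ldots,f_{j-1}$ added. These come from distinct edges meeting $T$, so $H_j$ is a minor of $H$. Conditioning successively gives
\[
Q(A)=\prod_{j=1}^k\bigl(1-\Prob_{H_j}[f_j\subseteq I]\bigr).
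\]
Write $f_j=\{z_1,\ldots,z_l\}$ and $H_{j,z_s}:=H_j/z_1/\cdots/z_{s-1}$. Then $\Prob_{H_j}[f_j\subseteq I]=\prod_sx_{H_{j,z_s}}(z_s)$. This remains true if one of the factors is zero, since both sides then vanish.
\end{proof}

For $T=A=\{z\}$, the lemma gives the tree recursion
\begin{equation}\label{eq:recursion}
\frac{x_H(z)}{1-x_H(z)}=\lambda_z\exp\Bigl(-\sum_{j=1}^ku_j\Bigr),
\end{equation}
with one term for each edge containing $z$. The exception is when $\{z\}$ is itself an edge, in which case $x_H(z)=x_H'(z)=0$.

\section{The scalar inequality and descent of the potential}\label{sec:descent}

\subsection{Elementary properties of the potential}

The function $\Phi$ in \eqref{eq:Phi} is nonnegative by the inequality of arithmetic and geometric means. It is convex, because the geometric mean is concave, and it is homogeneous of degree one. Jensen's inequality therefore takes the form
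\begin{equation}\label{eq:jensen}
\Phi\Bigl(\sum_ju_j,\sum_ju'_j\Bigr)\leqslant\sum_j\Phi(u_j,u_j').
\end{equation}
In two variables, $\Phi(u,u')=(\sqrt u-\sqrt{u'})^2$.

\begin{lemma}[Scalar inequalities]\label{lem:scalar}
For all $u,u'\geqslant0$,
\begin{equation}\label{eq:scalar}
\Phi(e^{-u},e^{-u'})\leqslant\frac1e\,\Phi(u,u'),
\qquad
\Phi\Bigl(\frac u{1+u},\frac{u'}{1+u'}\Bigr)\leqslant\Phi(u,u').
\end{equation}
Moreover, let $l\geqslant1$, and let $x_s,x'_s\in[0,\eps]$ satisfy $\Phi(x_s,x_s')\leqslant\delta$ for $1\leqslant s\leqslant l$. If $u=-\log(1-\prod_sx_s)$ and $u'=-\log(1-\prod_sx'_s)$, then
\begin{equation}\label{eq:edge}
\Phi(u,u')\leqslant\frac\delta{(1-\eps)^2},
\qquad
|u-u'|\leqslant\sqrt\delta.
\end{equation}
\end{lemma}

\begin{proof}
For $t\geqslant0$, the derivative of $e^{-t^2/2}$ has absolute value $te^{-t^2/2}\leqslant e^{-1/2}$, and the derivative of $t/\sqrt{1+t^2}$ lies in $(0,1]$. Applying the mean value theorem between $\sqrt u$ and $\sqrt{u'}$ gives \eqref{eq:scalar}.

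Put $y=\prod_sx_s$ and $y'=\prod_sx'_s$. Replace the factors one at a time. Since $\sqrt\eps\leqslant1/2$,
\[
|\sqrt y-\sqrt{y'}|\leqslant l\,2^{1-l}\sqrt\delta\leqslant\sqrt\delta.
\]
The function $g(t)=\sqrt{-\log(1-t^2)}$ satisfies $g(t)\geqslant t$, so
\[
0\leqslant g'(t)=\frac t{(1-t^2)g(t)}\leqslant\frac1{1-\eps}
\qquad(0<t\leqslant\sqrt\eps).
\]
As $\sqrt u=g(\sqrt y)$ and $\sqrt{u'}=g(\sqrt{y'})$, the first bound in \eqref{eq:edge} follows. Finally,
\[
|u-u'|\leqslant\frac{|y-y'|}{1-\eps}\leqslant\frac{2\sqrt\eps}{1-\eps}\sqrt\delta\leqslant\sqrt\delta.
\qedhere
\]
\end{proof}

\subsection{Descent at one vertex}

For $S\subseteq V$ and $v\in V$, define
\begin{equation}\label{eq:X}
X_S(v):=\max_{H,z}\Phi\bigl(x_H(z),x'_H(z)\bigr)\in[0,1].
\end{equation}
The maximum is over minors $H$ of $\mathcal H$ with no site over $S$, and over sites $z$ of $H$ lying over $v$. If there is no such pair, in particular if $v\in S\cup\Lambda$, we set $X_S(v)=0$. These quantities are functions of $\omega$.

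The first estimate below is the descent inequality. The second is much cruder, but it removes a whole ball from further consideration.

\begin{proposition}[One-step estimates]\label{prop:descent}
If $\dist(v,\Lambda)\geqslant4$, then for every $S\subseteq V$,
\begin{align}
X_S(v)&\leqslant\frac1{e\,r_v(1-\eps)^2}
\Bigl(\sum_{w\sim v}X_S(w)+(1+D_v)\max_{w\in B_2(v)}X_S(w)\Bigr),\label{eq:fine}\\
X_S(v)&\leqslant\Delta^7\max_{w\in B_4(v)}X_{S\cup B_2(v)}(w).\label{eq:crude}
\end{align}
\end{proposition}

\begin{proof}
Let $H$ and $z$ be as in \eqref{eq:X}, and write $x=x_H(z)$ and $x'=x'_H(z)$. We may assume that $\{z\}$ is not an edge of $H$.

\emph{The descent inequality.}
We have $\lambda_z=\lambda'_z=1/r_v$. By \eqref{eq:recursion}, both parts of \eqref{eq:scalar}, homogeneity and \eqref{eq:jensen},
\[
\Phi(x,x')
\leqslant\frac1{r_v}\Phi\bigl(e^{-\sum_ju_j},e^{-\sum_ju_j'}\bigr)
\leqslant\frac1{e\,r_v}\sum_j\Phi(u_j,u'_j).
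\]
The minors in \eqref{eq:product} have no site over $S$. By \eqref{eq:x-small} and \eqref{eq:edge}, the $j$-th term is at most $(1-\eps)^{-2}$ times the largest value of $X_S(w)$ among vertices $w$ with a site in $f_j$. Each neighbor $w$ of $v$ accounts for at most one edge of type (1), and that edge contributes at most $X_S(w)$. There are at most $1+D_v$ other edges containing $z$, and their sites lie over $B_2(v)$. This proves \eqref{eq:fine}.

\emph{The crude estimate.}
Let $T$ be the set of all sites of $H$ over $B_2(v)$, and let $\delta$ be the maximum in \eqref{eq:crude}. The number of edges meeting $T$ is at most
\[
2(\Delta^2+1)(3\Delta+1)\leqslant8\Delta^3.
\]
Their sites lie over $B_4(v)$, and the minors in \eqref{eq:product} have no site over $S\cup B_2(v)$. Hence, by \eqref{eq:edge}, for each $A\subseteq T$ either $Q(A)=Q'(A)=0$ or
\[
|\log Q(A)-\log Q'(A)|\leqslant8\Delta^3\sqrt\delta.
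\]
By \eqref{eq:Q},
\[
x=\frac{\sum_{A\subseteq T,\ z\in A}\lambda^AQ(A)}{\sum_{A\subseteq T}\lambda^AQ(A)},
\]
and $x'$ is given by the same formula with $Q'$, because $\lambda=\lambda'$ on $T$. Thus each of $\sqrt x,\sqrt{x'}$ is at least $\exp(-8\Delta^3\sqrt\delta)$ times the other. Both are at most $1$, so
\[
\Phi(x,x')\leqslant64\Delta^6\delta\leqslant\Delta^7\delta.
\qedhere
\]
\end{proof}

\section{Good and bad vertices}\label{sec:bad}

Call a free vertex $v$ \emph{good} if
\begin{equation}\label{eq:good}
r_v\geqslant\Bigl(1+\frac\eta2\Bigr)\frac\Delta e
\qquad\text{and}\qquad
D_v\leqslant\frac{\eta\Delta}{2000},
\end{equation}
and \emph{bad} otherwise. This section contains the only use of triangle-freeness.

We use the bounded differences inequality~\cite{McD} in the following form. Suppose $Y$ is a function of at most $\Delta$ independent random variables, and changing one of them changes $Y$ by at most $1$. Then for $t>0$,
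\begin{equation}\label{eq:mcd}
\Prob[Y\geqslant\E Y+t]\leqslant e^{-2t^2/\Delta},
\qquad
\Prob[Y\leqslant\E Y-t]\leqslant e^{-2t^2/\Delta}.
\end{equation}

\begin{lemma}[Separated bad vertices]\label{lem:bad}
There is an absolute constant $c_0>0$ with the following property. If $v_1,\ldots,v_t$ are at mutual distance at least $3$, and each is at distance at least $2$ from $\Lambda$, then
\[
\Prob[v_1,\ldots,v_t\text{ are all bad}]\leqslant\exp(-c_0\eta^2\Delta t).
\]
\end{lemma}

\begin{proof}
Let $v$ be one of these vertices.

\emph{Step 1: available colors.}
We construct an event $\mathcal E_v$, depending only on $\sigma|_{N(v)}$, outside which the first condition in \eqref{eq:good} holds. Under hypothesis (G), take $\mathcal E_v=\emptyset$, since
\[
r_v\geqslant q-2-\Delta\geqslant\frac\Delta e+\eta\Delta-2.
\]

Under hypothesis (T), condition on $\sigma$ outside $N(v)$. The set $N(v)$ is independent, so the colors $\sigma_w$ for $w\sim v$ are now independent. Each is uniform on the list $L_w$ of colors not used by the neighbors of $w$, and $|L_w|\geqslant q-\Delta\geqslant\eta\Delta$. A color $c\in[q]$ is absent from $N(v)$ with probability
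\[
p_c=\prod_{w\sim v:\ c\in L_w}\Bigl(1-\frac1{|L_w|}\Bigr).
\]
Since $l\log(1-1/l)\geqslant-1-1/(l-1)$,
\[
\prod_{c=1}^qp_c=\prod_{w\sim v}\Bigl(1-\frac1{|L_w|}\Bigr)^{|L_w|}\geqslant e^{-(1+\eps)\Delta}\geqslant e^{-q}.
\]
Let $Y$ be the number of colors absent from $N(v)$ in $\sigma$. The inequality $\Phi(p_1,\ldots,p_q)\geqslant0$ gives, for the conditional expectation,
\[
\E Y=\sum_{c=1}^qp_c\geqslant\frac qe\geqslant\frac{(1+\eta)\Delta}e.
\]
Also, $|N(v)\cap U|$ has conditional mean at most $\eps\Delta\leqslant\eta\Delta/24$. Let
\[
\mathcal E_v:=\Bigl\{Y<\frac{(1+\eta)\Delta}e-\frac{\eta\Delta}{12}\Bigr\}\cup\Bigl\{|N(v)\cap U|>\frac{\eta\Delta}{12}\Bigr\}.
\]
By \eqref{eq:mcd},
\begin{equation}\label{eq:pi1}
\Prob\bigl[\mathcal E_v\bigm|\sigma|_{V\setminus N(v)}\bigr]\leqslant\pi_1:=2e^{-\eta^2\Delta/288}.
\end{equation}
Recoloring introduces at most $|N(v)\cap U|$ new colors on $N(v)$. Thus, outside $\mathcal E_v$,
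\[
r_v\geqslant Y-2-|N(v)\cap U|
\geqslant\frac{(1+\eta)\Delta}e-\frac{\eta\Delta}6-2
\geqslant\Bigl(1+\frac\eta2\Bigr)\frac\Delta e,
\]
where we used $1/(2e)>1/6$.

\emph{Step 2: additional edges.}
Let $\mathcal E'_v$ be the event that the second condition in \eqref{eq:good} fails. Condition on $\sigma$ and $\tau$. The sequences $\kappa_w$ are then independent, and $\mathcal E_v'$ depends only on those with $w\in B_1(v)$.

Each trial at $v$ succeeds with probability at least $1-\Delta/(q-2)\geqslant\eta/2$. Hence
\[
\Prob\bigl[k_v>\eta\Delta/4000\bigm|\sigma,\tau\bigr]\leqslant e^{-\eta^2\Delta/8000}.
\]
For $w\sim v$, the color $\tau_v$ occurs in $\kappa_w$ only if it lies outside $F_w$ and is drawn before every color of $F_w$. This has probability at most $1/(|F_w|+1)\leqslant\eps$. The second term of \eqref{eq:Dv} is therefore a sum of independent indicators with mean at most $\eps\Delta\leqslant\eta\Delta/8000$. By \eqref{eq:mcd}, it exceeds $\eta\Delta/4000$ with probability at most $\exp(-2\eta^2\Delta/8000^2)$. Consequently,
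\begin{equation}\label{eq:pi2}
\Prob[\mathcal E'_v\mid\sigma,\tau]\leqslant\pi_2:=2e^{-2\eta^2\Delta/8000^2}.
\end{equation}

\emph{Step 3: several vertices.}
The balls $B_1(v_1),\ldots,B_1(v_t)$ are disjoint. Given $\sigma$ and $\tau$, the events $\mathcal E'_{v_i}$ are therefore independent. For $j\neq i$, the event $\mathcal E_{v_j}$ is determined by $\sigma$ outside $N(v_i)$. Using \eqref{eq:pi2}, and then \eqref{eq:pi1} repeatedly, we obtain for each $J\subseteq\{1,\ldots,t\}$
\[
\Prob\Bigl[\bigcap_{i\in J}\mathcal E_{v_i}\cap\bigcap_{i\notin J}\mathcal E'_{v_i}\Bigr]\leqslant\pi_1^{|J|}\pi_2^{t-|J|}.
\]
A bad vertex $v$ satisfies $\mathcal E_v$ or $\mathcal E_v'$. Summing over $J$ gives the bound $(\pi_1+\pi_2)^t$, which proves the lemma with $c_0=8000^{-2}$.
\end{proof}

\section{From descent to uniform boundary convergence}\label{sec:uniform}

The maxima in Proposition~\ref{prop:descent} are attained at vertices that depend on $\omega$. To apply Lemma~\ref{lem:bad}, we replace them by averages with deterministic weights. This costs little after raising the potential to the power
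\[
m:=\log\Delta\geqslant5.
\]
Define
\[
P(v,w):=\frac1{1+\eta/8}\left(\frac{\one_{\{w\sim v\}}}\Delta+\frac\eta8\cdot\frac{\one_{\{w\in B_4(v)\}}}{2\Delta^4}\right).
\]
Since $|B_4(v)|\leqslant2\Delta^4$, we have $\sum_wP(v,w)\leqslant1$. Put $\rho:=e^{-\eta/4}$.

\begin{lemma}[Averaged descent]\label{lem:averaged}
Let $\dist(v,\Lambda)\geqslant4$ and $S\subseteq V$. If $v$ is good, then
\begin{equation}\label{eq:good-step}
X_S(v)^m\leqslant\rho^m\sum_wP(v,w)X_S(w)^m.
\end{equation}
If $v$ is bad, then
\begin{equation}\label{eq:bad-step}
X_S(v)^m\leqslant\Delta^{8m}\sum_wP(v,w)X_{S\cup B_2(v)}(w)^m.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $v$ is good, and set
\[
M_1:=\Bigl(\frac1\Delta\sum_{w\sim v}X_S(w)^m\Bigr)^{1/m},
\qquad
M_2:=\Bigl(\frac1{2\Delta^4}\sum_{w\in B_4(v)}X_S(w)^m\Bigr)^{1/m}.
\]
H\"older's inequality gives $\sum_{w\sim v}X_S(w)\leqslant\Delta M_1$. Also,
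\[
\max_{w\in B_2(v)}X_S(w)\leqslant(2\Delta^4)^{1/m}M_2\leqslant e^5M_2\leqslant150M_2,
\]
and $1+D_v\leqslant\eta\Delta/1200$. Substituting these bounds and \eqref{eq:good} into \eqref{eq:fine} yields
\[
X_S(v)\leqslant\frac{M_1+(\eta/8)M_2}{(1+\eta/2)(1-\eps)^2}.
\]
By convexity of $t\mapsto t^m$,
\[
\bigl(M_1+(\eta/8)M_2\bigr)^m\leqslant(1+\eta/8)^m\sum_wP(v,w)X_S(w)^m.
\]
Finally, \eqref{eq:eta} and \eqref{eq:eps} give
\[
\log\frac{1+\eta/8}{(1+\eta/2)(1-\eps)^2}\leqslant\frac\eta8-\frac\eta2+\frac{\eta^2}8+3\eps\leqslant-\frac\eta4.
\]
This proves \eqref{eq:good-step}.

For $w\in B_4(v)$ we have $P(v,w)\geqslant\eta/(18\Delta^4)\geqslant\Delta^{-5}$. Thus \eqref{eq:bad-step} follows from \eqref{eq:crude} and $7m+5\leqslant8m$.
\end{proof}

\begin{proposition}[Uniform boundary convergence]\label{prop:uniform}
For every free vertex $v$ and every integer $n$ with $0\leqslant4n\leqslant\dist(v,\Lambda)$,
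\[
\E\sqrt{X_\emptyset(v)}\leqslant e^{-\eta n/16}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: expansion over paths.}
Apply Lemma~\ref{lem:averaged} $n$ times, starting from $v_0=v$ and $S=\emptyset$, and bound the last potential by $1$. Each step moves a distance at most $4$, so $v_0,\ldots,v_{n-1}$ are all at distance at least $4$ from $\Lambda$.

After a step from a bad vertex $v_i$, the set $S$ contains $B_2(v_i)$. Since $X_S$ vanishes on $S$, we may discard every path that returns to this ball. On the remaining paths, the bad vertices among $v_0,\ldots,v_{n-1}$ are at mutual distance at least $3$.

Call a set $J\subseteq\{0,\ldots,n-1\}$ separated for a path if $\dist(v_i,v_j)\geqslant3$ for all distinct $i,j\in J$. Using $\rho^{-1}\leqslant\Delta$, we obtain
\[
X_\emptyset(v)^m\leqslant\rho^{mn}\sum_{v_1,\ldots,v_n}\ \prod_{i=0}^{n-1}P(v_i,v_{i+1})
\sum_{J\text{ separated}}\Delta^{9m|J|}\,\one_{\{v_i\text{ is bad for all }i\in J\}}.
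\]

\emph{Step 2: taking expectations.}
Only the indicators on the right are random. By \eqref{eq:eta}, if $c_0K^2\geqslant10$, then
\[
\exp(-c_0\eta^2\Delta)\leqslant\exp(-10\log^2\Delta)=\Delta^{-10m}.
\]
By Lemma~\ref{lem:bad}, the inner sum has expectation at most
\[
\sum_{J\subseteq\{0,\ldots,n-1\}}\Delta^{-m|J|}=(1+\Delta^{-m})^n\leqslant e^{\eta mn/8}.
\]
The weights of the paths sum to at most $1$. Hence $\E X_\emptyset(v)^m\leqslant e^{-\eta mn/8}$, and Jensen's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a minor $H$ and a site $z$ over $v$, \eqref{eq:x-small} gives
\[
|x_H(z)-x'_H(z)|\leqslant2\sqrt\eps\,\sqrt{\Phi\bigl(x_H(z),x_H'(z)\bigr)}\leqslant\sqrt{X_\emptyset(v)}.
\]
Taking the largest permitted $n$ in Proposition~\ref{prop:uniform}, and using $e^{\eta/16}\leqslant2$, we get
\begin{equation}\label{eq:final}
\E\sqrt{X_\emptyset(v)}\leqslant2e^{-\eta\,\dist(v,\Lambda)/64}.
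\end{equation}

By Lemma~\ref{lem:hidden},
\[
\begin{aligned}
\mu^\xi[\sigma_v=a]-\mu^\xi[\sigma_v=b]
&=\mu^\xi[\sigma_v=a]-\mu^{\xi^{ab}}[\sigma_v=a]\\
&=\E\bigl[x_{\mathcal H}(v,a)-x'_{\mathcal H}(v,a)\bigr].
\end{aligned}
\]
The absolute value of this difference is bounded by \eqref{eq:final}. Since $a$ and $b$ were arbitrary, taking $a=i$ and averaging over all $b\in[q]$ proves \eqref{eq:main}.

For \eqref{eq:main-set}, use the same $\omega$ for both boundary conditions, as Lemma~\ref{lem:hidden} permits. Reveal the sites over $\Gamma$ one at a time in the two hard-core models, using an optimal coupling at each step. As long as the outcomes agree, the two conditional laws are the hard-core models on a common minor. The first disagreement therefore occurs at a given site over $v$ with probability at most $\sqrt{X_\emptyset(v)}$. If no disagreement occurs, the two colorings agree on $\Gamma$. There are two sites over each vertex, so \eqref{eq:final} gives \eqref{eq:main-set}.
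\end{proof}

\section{Gibbs measures and the complementary parameter range}\label{sec:gibbs}

\subsection{Invariance of Gibbs measures}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}]
Let $\nu$ be a Gibbs measure and let $\Gamma$ be a finite set of vertices. For $n\geqslant1$, let $G_n$ be the subgraph induced by the vertices within distance $n$ of $\Gamma$, and let $\Lambda_n$ consist of those at distance exactly $n$. By the DLR equations, the marginal $\nu_\Gamma$ is a mixture of the measures $\mu^\xi_\Gamma$ on $G_n$, over admissible $\xi:\Lambda_n\to[q]$.

By \eqref{eq:main-set}, the total variation distance between $\nu_\Gamma$ and its image under the exchange of two colors is at most $4|\Gamma|e^{-\eta n/64}$. Letting $n\to\infty$ shows that $\nu$ is invariant under every transposition of colors, and hence under every permutation.
\end{proof}

\subsection{Location of the threshold}

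\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Choose $\Delta_0$ so that $K\log\Delta/\sqrt\Delta\leqslant1/10$ for all $\Delta\geqslant\Delta_0$. For such $\Delta$, both upper bounds follow from Theorem~\ref{thm:main} with $\eta=K\log\Delta/\sqrt\Delta$. For $\Delta<\Delta_0$, apply the theorem with degree bound $\Delta_0$ and $\eta=1/10$. It gives weak spatial mixing for all $q\geqslant2\Delta_0$, and we enlarge $C$ accordingly.

The lower bound is the frozen coloring of Brightwell and Winkler~\cite{BW}. Suppose $2\leqslant q\leqslant\Delta$. Color the rooted $(\Delta-1)$-ary tree of height $n$ so that the children of each nonleaf vertex use exactly the $q-1$ colors different from its own. The colors of the leaves then determine the color of every other vertex, including the root. These trees are triangle-free and have maximum degree at most $\Delta$. Hence \eqref{eq:wsm} fails for them, and $q_\Delta\geqslant\Delta+1$.
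\end{proof}

\begin{thebibliography}{99}

\bibitem{BBR}
F.~Bencs, K.~Berrekkal and G.~Regts.
Deterministic approximate counting of colorings with fewer than $2\Delta$ colors via absence of zeros.
arXiv:2408.04727.

\bibitem{BKMP}
N.~Berger, C.~Kenyon, E.~Mossel and Y.~Peres.
Glauber dynamics on trees and hyperbolic graphs.
\emph{Probab. Theory Related Fields} 131 (2005).

\bibitem{BW}
G.~R.~Brightwell and P.~Winkler.
Random colorings of a Cayley tree.
In \emph{Contemporary Combinatorics}, Bolyai Soc. Math. Stud. 10, 2002.

\bibitem{ChenLiu}
X.~Chen and K.~Liu.
A spectral local-to-global principle for spin systems on graphs with girth at least five.
arXiv:2608.25491.

\bibitem{CLMM}
Z.~Chen, K.~Liu, N.~Mani and A.~Moitra.
Strong spatial mixing for colorings on trees and its algorithmic applications.
arXiv:2304.01954.

\bibitem{DF}
M.~Dyer and A.~Frieze.
Randomly coloring graphs with lower bounds on girth and maximum degree.
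\emph{Random Structures Algorithms} 23 (2003).

\bibitem{GKM}
D.~Gamarnik, D.~Katz and S.~Misra.
Strong spatial mixing of list coloring of graphs.
\emph{Random Structures Algorithms} 46 (2015).

\bibitem{GMP}
L.~A.~Goldberg, R.~Martin and M.~Paterson.
Strong spatial mixing with fewer colors for lattice graphs.
\emph{SIAM J. Comput.} 35 (2005).

\bibitem{JMV}
V.~Jain, C.~Mizgerd and E.~Vigoda.
Sampling colorings close to the maximum degree: non-Markovian coupling and local uniformity.
arXiv:2604.11938.

\bibitem{Jonasson}
J.~Jonasson.
Uniqueness of uniform random colorings of regular trees.
\emph{Statist. Probab. Lett.} 57 (2002).

\bibitem{LLY}
L.~Li, P.~Lu and Y.~Yin.
Correlation decay up to uniqueness in spin systems.
In \emph{Proc. SODA}, 2013.

\bibitem{LiuLu}
J.~Liu and P.~Lu.
FPTAS for counting monotone CNF.
In \emph{Proc. SODA}, 2015.

\bibitem{McD}
C.~McDiarmid.
On the method of bounded differences.
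In \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.

\bibitem{SalasSokal}
J.~Salas and A.~D.~Sokal.
Absence of phase transition for antiferromagnetic Potts models via the Dobrushin uniqueness theorem.
\emph{J. Stat. Phys.} 86 (1997).

\bibitem{ShaoShi}
Shao and Shi.
Preprint on Glauber dynamics for colorings via hidden hard-core models, 2026.
Results quoted from the account in Z.~Li, S.~Liu and K.~Yang, Counting anti-ferromagnetic Potts models on random regular bipartite graphs, arXiv:2606.21250.

\bibitem{SSSY}
A.~Sinclair, P.~Srivastava, D.~\v{S}tefankovi\v{c} and Y.~Yin.
Spatial mixing and the connective constant: optimal bounds.
\emph{Probab. Theory Related Fields} 168 (2017).

\bibitem{Sly}
A.~Sly.
Uniqueness thresholds on trees versus graphs.
\emph{Ann. Appl. Probab.} 18 (2008).

\bibitem{WSK}
J.-S.~Wang, R.~H.~Swendsen and R.~Koteck\'y.
Antiferromagnetic Potts models.
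\emph{Phys. Rev. Lett.} 63 (1989).

\bibitem{Weitz}
D.~Weitz.
Counting independent sets up to the tree threshold.
In \emph{Proc. STOC}, 2006.

\bibitem{WXY}
W.~Wu, Y.~Xu and K.~Yang.
The sharp uniqueness threshold for the antiferromagnetic Potts model on regular trees.
arXiv:2611.32635.

\bibitem{Yang}
X.~Yang.
Glauber dynamics for sampling colorings: rapid mixing above $(1+1/\mathrm e)\Delta$ via hidden hard-core models.
arXiv:2611.04699.

\end{thebibliography}

\end{document}
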